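# A Minimax Theory of Treatment Effect Estimation Under Weak Overlap

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study estimation of the average treatment effect when the propensity score is unknown and may come arbitrarily close to zero or one. For Hölder propensity scores and outcome regressions of any smoothness, we determine the minimax rate up to logarithmic factors. Overlap and covariate tails enter through two transfer functions, and the covariate law is otherwise arbitrary. The rates contain a mixed regime in which overlap and smoothness interact. Because of it, a finite efficiency bound and the classical smoothness threshold do not together guarantee root-$n$ estimation. The upper bound is attained by a design-adaptive estimator, which is efficient throughout the interior of the root-$n$ region. We also find the minimax exponent for regular designs.

*Keywords:* Average Treatment Effect, Minimax, Overlap, Semiparametric Efficiency, Transfer Function.

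## 1 Introduction

The average treatment effect is the standard summary of an observational study in economics and medicine. Under unconfoundedness, it is identified by comparing treated and control units with the same covariates [19]. This comparison requires *overlap*: the propensity score $\pi$, which is the conditional probability of treatment, must lie in $(0,1)$. Most of the theory assumes *strict overlap*, meaning that $\pi$ stays away from $0$ and $1$. That assumption fails for a probit model with Gaussian covariates, and it becomes more restrictive as covariates are added [4].

Under strict overlap, the limits of root-$n$ estimation are understood. Let the propensity score be $\alpha$-smooth and the outcome regressions $\beta$-smooth in dimension $d$. Then $\alpha+\beta\ge d/2$ is necessary [18]. If the inequality is strict and the covariate density is bounded above and below, efficient estimators exist [16, 10, 12].

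Under *weak overlap*, the efficiency bound can be infinite, which rules out regular root-$n$ estimation [8]. One can change the estimand [3], trim the weights and correct the inference [11], or optimise an estimator conditionally on the design [1]. For a known propensity score and a kernel class of outcome regressions, the optimal risk is characterised in [13]. For an unknown one, [5] gives sufficient conditions for the validity of thresholded doubly robust inference.

To our knowledge, two basic questions have remained open. What is the minimax rate under weak overlap when both nuisance functions are unknown? And when the efficiency bound is finite, how much smoothness is needed to attain it?

We answer both using an idea that Zamolodtchikov [22] developed for regression under covariate shift. There, the estimator adapts its resolution to the local amount of data. Its pointwise error is then integrated by means of a *transfer function*, a negative moment of the source density under the target law. In our problem the treated units are the source and the population is the target. The new difficulty is that the source density must itself be estimated in relative error, precisely where it is small. This produces an additional regime. For example, if $1/\pi$ and $1/(1-\pi)$ have $\gamma>1$ moments and the covariates are bounded, the root-$n$ threshold becomes
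$$\beta+\alpha\min\Big\{1,\frac{\gamma-1}{2}\Big\}=\frac d2 .$$
One moment makes the efficiency bound finite, but three are needed to preserve the classical threshold.

**Paper organisation.** Section 2 sets up the model. Section 3 states and interprets the results. Section 4 describes the transfer functions, the estimator and the role of the assumptions. The proofs are in the appendices.

**Notations.** We write $a\wedge b$ and $a\vee b$ for the minimum and maximum, and $|B|$ for Lebesgue measure. The constants $c,C$ and those implicit in $\lesssim$ and $\asymp$ depend only on the parameters of the class. Throughout, $n$ is larger than such a constant.

## 2 Preliminaries

**Observational model.** We observe $n$ independent copies of $(X,A,Y)\in\mathbb R^d\times\{0,1\}\times[0,1]$. Let $Q$ be the law of $X$, and put
$$\pi(x)=\mathbb P(A=1\mid X=x),\qquad \mu_a(x)=\mathbb E[Y\mid X=x,A=a],\qquad \tau=\int(\mu_1-\mu_0)\,dQ .$$
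The Hölder ball $\mathcal H(L,\beta)$ consists of the functions $\mathbb R^d\to[0,1]$ whose partial derivatives up to order $\lceil\beta\rceil-1$ are bounded by $L$, those of the highest order being Hölder with exponent $\beta+1-\lceil\beta\rceil$ and constant $L$. We fix $\alpha,\beta>0$ and always assume $\pi\in\mathcal H(L,\alpha)$ and $\mu_0,\mu_1\in\mathcal H(L,\beta)$.

**Loss.** The minimax risk over a class $\mathcal P$ is $\mathcal R_n(\mathcal P)=\inf_{\hat\tau}\sup_{\mathcal P}\mathbb E|\hat\tau-\tau|$. The efficiency bound [6] is the variance of
$$\varphi=\mu_1(X)-\mu_0(X)+\frac{A(Y-\mu_1(X))}{\pi(X)}-\frac{(1-A)(Y-\mu_0(X))}{1-\pi(X)} .$$

**Transfer functions.** Partition $\mathbb R^d$ into the unit cubes $z+[0,1)^d$, $z\in\mathbb Z^d$. Let $q_1(x)$ be the $Q$-mass of the cube containing $x$.

**Definition 1 (Transfer functions).** For $\gamma>0$ and $s\in(0,1]$, set
$$\mathcal T(\gamma)=\mathbb E\big[(\pi(X)\wedge(1-\pi(X)))^{-\gamma}\big],\qquad \mathcal S(s)=\mathbb E\big[q_1(X)^{-s}\big].$$

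**Definition 2.** The class $\mathcal P(\gamma,s)$ consists of the laws with $\mathcal T(\gamma)\le M$ and $\mathcal S(s)\le M$.

The law $Q$ need not have a density. Since $\mathcal S(1)$ counts the unit cubes charged by $Q$, the case $s=1$ covers all covariate laws on a bounded set.

**Regularity.** We also consider the design assumption customary in the literature.

**Definition 3.** The class $\mathcal P_{\rm reg}(\gamma)$ consists of the laws with $\mathcal T(\gamma)\le M$ such that $Q$ is supported on $[0,1]^d$ with a density in $[1/\theta,\theta]$, and both $p=\pi$ and $p=1-\pi$ satisfy the *local mass* condition
$$p(y)\le\theta\big(p(x)+\|x-y\|^\alpha\big),\qquad x,y\in[0,1]^d. \tag{1}$$

Condition (1) is automatic when $\alpha\le2$ and $\theta$ is large enough; see Section 4.3.

## 3 Main Results

Put $\kappa=1+\gamma/s$ and
$$r_{\rm b}=\frac{\alpha+\beta}{d},\qquad r_{\rm m}=\frac{\gamma\alpha+\beta}{\kappa\alpha+d},\qquad r_{\rm t}=\frac{\gamma}{\kappa},\qquad r=r_{\rm b}\wedge r_{\rm m}\wedge r_{\rm t}. \tag{2}$$
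In all lower bounds, $L$, $M$ and $\theta$ are assumed to exceed constants depending only on $(d,\alpha,\beta,\gamma)$.

### 3.1 Learnability and impact of weak overlap

**Theorem 4 (Upper bound).** There is an estimator $\hat\tau$, not depending on $(\gamma,s,M)$, such that for all $\gamma>0$ and $s\in(0,1]$,
$$\sup_{\mathcal P(\gamma,s)}\mathbb E|\hat\tau-\tau|\lesssim n^{-r}(\log n)^{11}+n^{-1/2}.$$

**Corollary 5 (Efficiency).** If $r>1/2$, then under every law in $\mathcal P(\gamma,s)$,
$$\sqrt n(\hat\tau-\tau)=n^{-1/2}\sum_{i=1}^n(\varphi_i-\tau)+o_{\mathbb P}(1)\ \rightsquigarrow\ \mathcal N(0,\operatorname{Var}\varphi).$$

None of the exponents can be improved.

**Theorem 6 (Lower bound).** For all $\gamma>0$ and $s\in(0,1]$,
$$\mathcal R_n(\mathcal P(\gamma,s))\gtrsim n^{-r}(\log n)^{-C}+n^{-1/2}.$$

A regular design prevents the poorly overlapping units from being spread thinly, and the exponent changes. Weak overlap can occur in $\mathcal P_{\rm reg}(\gamma)$ only when $\alpha\gamma<d$.

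**Theorem 7 (Regular designs).** If $\alpha\gamma<d$, let
$$\bar r=\frac{\alpha+\beta}{d}\wedge\frac{\gamma\alpha+\beta}{\alpha+d}\wedge\frac{\beta+d}{2\beta+d+d/\gamma}. \tag{3}$$
Otherwise let $\bar r=(\alpha+\beta)/d$. Then
$$\mathcal R_n(\mathcal P_{\rm reg}(\gamma))=n^{-(\bar r\wedge 1/2)+o(1)}.$$
If $\bar r>1/2$, the risk is of order $n^{-1/2}$ and the conclusion of Corollary 5 holds. The lower bound given by the middle term of (3) holds even if $Q$ is known to be uniform.

### 3.2 Analysis of the rates

**Regimes.** Comparing the exponents in (2) gives three cases.

- In the *bulk regime*, $(\alpha+\beta)/d\le(\gamma-1)/\kappa$ and $r=r_{\rm b}$. Weak overlap does not affect the exponent.
- In the *tail regime*, $\beta/d\ge\gamma/\kappa$ and $r=r_{\rm t}$. Further smoothness does not help.
- In the *mixed regime*, which is the remaining case, $r=r_{\rm m}$. All the parameters matter.

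**Phase transition.** The following conditions give efficient root-$n$ estimation. If either inequality in the middle column is strictly reversed, every estimator is polynomially slower.

| Design | Conditions | Classical threshold preserved for |
|---|---|---|
| Arbitrary, $s=1$ | $\gamma>1$ and $\beta+\alpha\min\{1,\frac{\gamma-1}2\}>\frac d2$ | $\gamma\ge3$ |
| Regular, $\alpha\gamma<d$ | $\gamma>1$ and $\beta+\alpha\min\{1,\gamma-\frac12\}>\frac d2$ | $\gamma\ge3/2$ |

### 3.3 Heuristics, related works and examples

**Heuristics for the mixed regime.** The units with propensity about $t$ can have total mass $t^\gamma$, and can be spread out to density $t^{\gamma/s}$. The treated among them then have density $t^\kappa$ and spacing $h=(nt^\kappa)^{-1/d}$. Over this distance the outcome regression varies by $(1\wedge h)^\beta$, and the propensity score varies by a relative amount $1\wedge h^\alpha/t$. Correlation between the two variations is confounding that the data cannot reveal. Its size is
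$$t^\gamma\,(1\wedge h)^\beta\,(1\wedge h^\alpha/t).$$
The maximum is reached at $t=1$, at $t=h^\alpha$, or at $h=1$. These are the three regimes.

**Related work.** From [22] we take the transfer function, the pointwise choice of resolution, and the integration of pointwise errors through $a\wedge b\le a^\lambda b^{1-\lambda}$. That paper concerns regression with smoothness at most one and does not treat functionals.

Our estimator has the doubly robust form of [17], with undersmoothed nuisance estimates fitted on separate folds as in [14, 12]. The series used to invert $\pi$ is in the spirit of higher-order influence functions [16, 10]. The exponent $r_{\rm b}$ under strict overlap already appears in this line of work. We claim no novelty for it, and prove its lower bound for completeness. The term $r_{\rm t}$ and the last term of (3) express irregular identification of the kind studied in [8, 11, 13]. The main new elements are the mixed exponents, their optimality, and an estimator that attains the rates for arbitrary $Q$ at every smoothness.

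The lower bounds combine the correlated bumps of [18] with moment matching [9, 21]. Moment matching was applied to small values of a smooth density in [7], and to treatment effects with discrete covariates in [23].

**Example 8.** Let $d=5$, $\alpha=2$, $\beta=1$ and $\gamma=1$. The efficiency bound is finite and $\alpha+\beta>d/2$. Nevertheless, the minimax exponent is $3/7$ for regular designs and $1/3$ for arbitrary bounded designs. Root-$n$ estimation returns for $\gamma>5/4$ and $\gamma>5/2$, respectively.

**Example 9 (Gaussian covariates).** Let $X$ be standard Gaussian and $\pi=\Phi\circ g\in\mathcal H(L,\alpha)$, where $\Phi$ is the normal distribution function and $|g(x)|\le C+b\|x\|$ with $0<b<1$. Then $\hat\tau$ is efficient whenever $\beta+\alpha\min\{1,(b^{-2}-1)/2\}>d/2$.

## 4 Transfer functions, estimator, and local mass

### 4.1 Transfer functions

If $X$ is uniform, the covariate density of the treated units is proportional to $\pi$. Thus $\mathbb E[\pi(X)^{-\gamma}]$ is, up to normalisation, the transfer function of [22] from the treated to the population. Likewise, $\mathcal S$ is the transfer function from $Q$ to itself, computed at unit resolution. In general, Hölder's inequality gives
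$$\mathbb E\big[(\pi q_1)(X)^{-r_{\rm t}}\big]\le\mathcal T(\gamma)^{1/\kappa}\,\mathcal S(s)^{1-1/\kappa},$$
so $r_{\rm t}$ plays the role of the integrability index of [22]. As in that paper, moments suffice to control the tails: $\mathbb E\|X\|^\rho<\infty$ implies $\mathcal S(s)<\infty$ for $s<\rho/(\rho+d)$.

### 4.2 Design-adaptive estimator

Let $J=\lceil\log_2n\rceil$, $k=J^8$ and $t_l=2^{-l}$. A *cell* is a half-open dyadic cube with side in $\{1,1/2,\dots,2^{-J}\}$. Let $\Pi$ be the space of polynomials of degree less than $\lceil\alpha\vee\beta\rceil$, let $D$ be its dimension, and let $C_1\ge1$ be the constant of Lemma 11.

**Smoother.** Suppose some units have been declared eligible. A *stencil* for $x$ in a cell $B\ni x$ is a set of at most $D$ eligible units with $X_i\in B$, together with coefficients $|c_i|\le C_1$, such that
$$\sum_i c_i\,p(X_i)=p(x)\qquad\text{for all }p\in\Pi .$$
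Its *value* for responses $Z_i$ is $\sum_ic_iZ_i$. If $B$ has side $h$, Taylor expansion at $x$ gives a known constant $C_0\ge1$ such that
$$\Big|\sum_ic_i\pi(X_i)-\pi(x)\Big|\le C_0h^\alpha,\qquad \Big|\sum_ic_i\mu_a(X_i)-\mu_a(x)\Big|\le C_0h^\beta. \tag{4}$$

The *depth* $K_B(x)$ is the largest number of pairwise disjoint stencils for $x$ in $B$. The *smoother of order $j$* selects the smallest cell $B\ni x$ with $K_B(x)\ge j$, and averages the values of $K_B(x)$ disjoint stencils. These are chosen by a fixed measurable rule that ignores the responses. The side of the selected cell is the *radius*. If no cell qualifies, the radius is infinite and the estimate is zero. The radius is a higher-order analogue of the distance to the $j$-th nearest neighbour.

We now estimate $\psi=\int\mu\,dQ$, where $\mu=\mu_1$. Split the sample into four equal folds, discarding at most three units.

**Outcome fold.** Apply the smoother of order $k$ to the outcomes of the treated units. Call the estimate $\hat\mu$ and its radius $R_\mu$.

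**Pilot fold.** Split this fold into subfolds $0,\dots,J$ of nearly equal size, and set $S_0=\mathbb R^d$. At stage $l$, apply the smoother of order $k/t_l$ to the treatments of the units of subfold $l$ lying in $S_l$. Call the estimate $\tilde\pi_l$ and its radius $R_l$. A point $x\in S_l$ is *sharp* if $C_0R_l(x)^\alpha\le t_l/16$. Define
$$S_{l+1}=\{x\in S_l\text{ sharp}:\tilde\pi_l(x)\le3t_l/8\},\qquad T_l=\{x\in S_l\text{ sharp}:\tilde\pi_l(x)>3t_l/8\}.$$

**Weight fold.** For $x\in S_l$, let $R_l'(x)$ be the radius of the smoother of order $k/t_l$ based on the units of this fold lying in $S_l$. Suppose $x\in T_l$ and $C_0R'_l(x)^\alpha\le t_l/16$. Divide the selected stencils into $4J$ nearly equal groups. Let $\hat\pi_1(x),\dots,\hat\pi_{4J}(x)$ be the group averages of their values for the responses $A_i$, and set
$$\hat w(x)=\frac1{t_l}\sum_{j=0}^{4J}\ \prod_{i=1}^{j}\Big(1-\frac{\hat\pi_i(x)}{t_l}\Big). \tag{5}$$
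At all other points set $\hat w(x)=0$.

**Evaluation fold.** With $\mathbb P_n$ the average over this fold, put
$$\hat\psi=\mathbb P_n\hat\phi,\qquad \hat\phi=\hat\mu(X)+A\hat w(X)(Y-\hat\mu(X)). \tag{6}$$

Average (6) over the four cyclic rotations of the folds. Subtract the corresponding estimate with $1-A$ in place of $A$, and clip the result to $[-2,2]$. This is $\hat\tau$.

### 4.3 Local mass assumptions

Theorems 4 and 6 require no local mass assumption. Its role in [22] is taken over by Lemma 10, which holds for every design.

In Theorem 7, condition (1) is immediate for $\alpha\le1$. For $1<\alpha\le2$, it follows from $p(x+u)+p(x-u)\le2p(x)+C\|u\|^\alpha$ and $p\ge0$. For $\alpha>2$ it is a real restriction, related to the flatness condition of [15].

We do not determine the exponent for densities bounded above and below when $\alpha>2$ and (1) is dropped. It lies between those of Theorems 4 and 7. We also leave open the exact subpolynomial factors, including at the boundary $r=1/2$, and adaptation to $\alpha$.

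## A Preliminary Results

### A.1 Control on the depth

**Lemma 10.** Take $n'\le n$ i.i.d. units, each declared eligible or not by the same fixed rule. Let $\nu(E)=\mathbb P(X_1\in E,\text{ unit 1 is eligible})$. For every cell $B$ and integer $j\ge1$,
$$\mathbb E\,\nu\{x\in B:K_B(x)<j\}\le\frac{4Dj}{n'},\qquad \mathbb E\int_B\frac{d\nu}{K_B\vee1}\lesssim\frac J{n'}.$$

*Proof.* Add one independent unit. Associate to each eligible unit in $B$ the linear form $p\mapsto p(X_i)$ on $\Pi$. Among these forms, choose a basis of their span with the largest absolute determinant (a barycentric spanner [2]). By Cramer's rule, every other form is a combination of this basis with coefficients in $[-1,1]$. Hence at most $D$ of the $n'+1$ units are eligible, lie in $B$, and have no stencil among the other units. Exchangeability gives
$$\mathbb E\,\nu\{x\in B:K_B(x)=0\}\le D/(n'+1).$$

Now form $2j$ disjoint batches of size $\lfloor n'/(2j)\rfloor$. For each batch, the expected $\nu$-mass of the points of $B$ without a stencil is at most $2Dj/n'$. If $K_B(x)<j$, more than half the batches contain no stencil for $x$. Markov's inequality gives the first claim. The second follows from $(K_B\vee1)^{-1}\le\sum_{i=0}^J2^{-i}\mathbf 1\{K_B<2^{i+1}\}$. ∎

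**Lemma 11.** There is $C_1=C_1(d,D)\ge1$ for which the following holds in $\mathcal P_{\rm reg}(\gamma)$. Let $B\subset[0,1]^d$ be a cell with $\pi\ge t$ on at least half its volume. For every $x\in B$, the depth in the outcome fold satisfies
$$\mathbb P\big(K_B(x)<c_1nt|B|\big)\le Ce^{-c_1nt|B|},$$
where $c_1>0$ is a constant.

*Proof.* Let $E=B\cap\{\pi\ge t\}$. By thinning, the treated units include a $\mathrm{Bin}(\lfloor n/4\rfloor,t|E|/\theta)$ number of independent uniform points of $E$.

Rescale $B$ to the unit cube and fix a basis $(p_i)$ of $\Pi$. The determinant $\det(p_i(z_j))_{i,j\le D}$ is a nonzero polynomial in $(z_1,\dots,z_D)$. For some $c>0$, the subset of $[0,1]^{dD}$ where its modulus is below $c$ therefore has volume at most $2^{-D-1}$. So $D$ uniform points of $E$ have determinant at least $c$ in modulus with probability at least $1/2$. In that case, Cramer's rule shows that they form a stencil for every $x\in B$, provided $C_1$ is large enough. Group the points into blocks of size $D$. The claim follows from Chernoff's bound, applied to the number of points and then to the number of successful blocks. ∎

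### A.2 Pointwise bias and variance bounds

**Idealised strata.** Modify the pilot by intersecting, at each stage, $S_{l+1}$ with $\{\pi\le t_{l+1}\}$ and $T_l$ with $\{\pi\ge t_l/4\}$. Then
$$\pi\le t_l\ \text{ on }S_l,\qquad t_l/4\le\pi\le t_l\ \text{ on }T_l. \tag{7}$$

In this modified procedure, fix $x$ and condition on the earlier subfolds and the covariates of subfold $l$. Suppose $x$ is sharp, with selected depth $K\ge k/t_l$. The centred version of $\tilde\pi_l(x)$ is a sum of independent terms bounded by $C_1/K$, with total variance at most $DC_1^2t_l/K$. Bernstein's inequality and (4) give $|\tilde\pi_l(x)-\pi(x)|\le t_l/8$ with probability at least $1-2e^{-ck}$. On that event the intersections do not remove $x$.

The sets built at stage $l$ are only evaluated at covariates from later subfolds or other folds, which are independent of them. By induction and a union bound, the original and modified procedures give the same output with probability at least $1-CnJe^{-ck}$. The exceptional event is negligible because $\hat\tau$ is bounded. We therefore assume (7) from now on.

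Let $\mathcal G$ be generated by the pilot fold, the covariates of the weight fold, and the covariates and treatments of the outcome fold. Put
$$\bar w=\mathbb E[\hat w\mid\mathcal G],\qquad \bar\mu=\mathbb E[\hat\mu\mid\mathcal G],\qquad a=|1-\pi\bar w|,\qquad b=|\bar\mu-\mu|.$$
Set $R_l=R'_l=0$ outside $S_l$, and define
$$H=1\wedge\max\{R_\mu,\,R_l,\,R'_l:0\le l\le J\},\qquad N=n/J^9.$$
We write $\mathbf P$ and $\mathbf E$ for probability and expectation over the data and an independent point $X\sim Q$, at which these functions are evaluated.

**Lemma 12.** We have $|\hat\mu|\lesssim1$, $a\lesssim1$ and $b\lesssim H^\beta$. On $\{\pi\ge2^{-J}\}$,
$$a\lesssim(1\wedge H^\alpha/\pi)+1/n.$$
Moreover, with $K$ the depth of the cell selected by the relevant smoother,
$$\operatorname{Var}(\hat\mu\mid\mathcal G)\lesssim\frac1K\le\frac1k,\qquad \operatorname{Var}(\pi\hat w\mid\mathcal G)\lesssim\frac{J}{t_lK}\le\frac Jk\quad\text{on }T_l.$$
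These variances vanish where the estimate is set to zero.

*Proof.* The claims about $\hat\mu$ follow from (4) and the conditional independence of disjoint stencils.

Suppose (5) is used at $x\in T_l$. Put $z=1-\pi(x)/t_l\in[0,3/4]$ and $Z_i=1-\hat\pi_i(x)/t_l$. Given $\mathcal G$, the $Z_i$ are independent. By (4) and (7), their conditional moments satisfy
$$|\mathbb EZ_i-z|\le e:=C_0R'_l(x)^\alpha/t_l\le1/16,\qquad \operatorname{Var}Z_i\le u:=CJ/(t_lK).$$
Thus $\|Z_i\|_2\le5/6$ for large $n$. Replacing one factor at a time gives
$$\Big|\prod_{i\le j}\mathbb EZ_i-z^j\Big|\le j(5/6)^{j-1}e,\qquad \Big\|\prod_{i\le j}Z_i-\prod_{i\le j}\mathbb EZ_i\Big\|_2\le j(5/6)^{j-1}\sqrt u.$$
Also $(\pi/t_l)\sum_{j=0}^{4J}z^j=1-z^{4J+1}$ and $z^{4J}\le1/n$. Summing over $j$ yields the variance bound and $a\lesssim e+1/n$. Where (5) is not used, $a=1$.

Finally, suppose $\pi(x)\ge2^{-J}$ and $C_0H(x)^\alpha\le\pi(x)/16$. By (7), $x$ is sharp at every stage it reaches and cannot belong to $S_{J+1}$. It therefore lies in some $T_l$, formula (5) is used, and $e\le C_0H^\alpha/\pi$. If instead $C_0H^\alpha>\pi/16$, the bound $a\lesssim1$ suffices. ∎

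**Lemma 13.** For every $t>0$ and every cell $B$ of side $h$,
$$\mathbf P(X\in B,\ \pi\ge t,\ H>h)\lesssim(Nt)^{-1}. \tag{8}$$
Consequently, in $\mathcal P(\gamma,s)$,
$$\mathbf P(\pi\ge t,\ H>h)\lesssim(Nth^d)^{-s}. \tag{9}$$

*Proof.* A radius can exceed $h$ at $x\in B$ only if $K_B(x)$ is below the order of the smoother. For $R_\mu$, Lemma 10 with $d\nu=\pi\,dQ$ gives a contribution at most $Ck/(nt)$. For $R_l$ and $R'_l$, condition on $S_l$ and take $\nu=Q(\cdot\cap S_l)$. This gives $CkJ/(nt_l)$. By (7), only the levels with $t_l\ge t$ contribute. Summing proves (8).

By (8), a unit cube $B'$ of positive mass contributes to (9) at most a constant times
$$Q(B')\wedge(Nth^d)^{-1}\le Q(B')^{1-s}(Nth^d)^{-s}.$$
The sum of $Q(B')^{1-s}$ over these cubes is $\mathcal S(s)$. ∎

**Proposition 14 (Bias-variance decomposition).** Let $\phi=\mu(X)+A(Y-\mu(X))/\pi(X)$, and let $\Omega=\{\pi\ge t\}$ for some $t>0$. Then
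$$\mathbb E\big|\mathbb P_n[\mathbf 1_\Omega(\hat\phi-\phi)]\big|\lesssim\mathbf E[ab]+\sqrt{J^5\Delta/n},\qquad \Delta:=\mathbf E\Big[\mathbf 1_\Omega\,\frac{a^2+b^2+J/k}{\pi}\Big]. \tag{10}$$

*Proof.* Put $g=1-\pi\hat w$. Then
$$\hat\phi-\phi=(1-A/\pi)(\hat\mu-\mu)-(A/\pi)\,g\,(Y-\hat\mu).$$
By Lemma 12, the variance of $\mathbb P_n[\mathbf 1_\Omega(\hat\phi-\phi)]$ given the other three folds has expectation $O(\Delta/n)$. Its conditional mean is $\int_\Omega g(\hat\mu-\mu)\,dQ=I_1+I_2-I_3$, where
$$I_1=\int_\Omega(1-\pi\bar w)(\bar\mu-\mu)\,dQ,\qquad I_2=\int_\Omega g(\hat\mu-\bar\mu)\,dQ,\qquad I_3=\int_\Omega\pi(\hat w-\bar w)(\bar\mu-\mu)\,dQ.$$
Clearly $\mathbb E|I_1|\le\mathbf E[ab]$.

For $I_2$, condition on $\mathcal G$ and the weight fold, and split the integral according to the selected cell. There are $J+1$ possible sides. Cells of the same side give independent centred terms. The inequalities of Minkowski and Cauchy–Schwarz, with Lemma 12, yield
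$$\mathbb EI_2^2\lesssim J\sum_B\mathbb E\Big[\int_{B\cap\Omega}\frac{g^2}{\pi}\,dQ\ \int_B\frac{\pi\,dQ}{K_B\vee1}\Big].$$
The two factors are independent, and the second has mean $O(J/n)$ by Lemma 10. Every point lies in $J+1$ cells, so $\mathbb EI_2^2\lesssim J^3\Delta/n$.

For $I_3$, condition on $\mathcal G$ and split according to both the level $l$ and the selected cell. Write $K_{B,l}$ for the depth in the weight fold at level $l$. The same argument gives
$$\mathbb EI_3^2\lesssim J^3\sum_{l,B}\mathbb E\Big[\int_{B\cap T_l\cap\Omega}\frac{b^2}{t_l}\,dQ\ \int_{B\cap S_l}\frac{dQ}{K_{B,l}\vee1}\Big].$$
Given the pilot and outcome folds, the first factor is fixed and the second has mean $O(J/n)$. The sets $T_l$ are disjoint and $\pi\le t_l$ on $T_l$. Hence $\mathbb EI_3^2\lesssim J^5\Delta/n$. ∎

### A.3 Priors with vanishing moments

**Lemma 15.** Let $u_1,\dots,u_m\in(0,1]$ be distinct and let $e\in\{0,1\}$. There are $\eta>0$ and a random pair $(U,\sigma)\in\{u_1,\dots,u_m\}\times\{-1,1\}$ such that
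$$\mathbb E[\sigma U^e]=\eta,\qquad \mathbb E[\sigma U^i]=0\quad\text{for integers }e<i<m.$$
For the nodes $u_i=i^2/m^2$, we have $\eta\ge1/(4m^2)$.

*Proof.* The Lagrange weights $\lambda_i=\prod_{j\ne i}u_j/(u_j-u_i)$ satisfy $\sum_i\lambda_ip(u_i)=p(0)$ whenever $\deg p<m$. Set $\eta^{-1}=\sum_i|\lambda_i|u_i^{-e}$, and give the pair $(u_i,\operatorname{sign}\lambda_i)$ probability $\eta|\lambda_i|u_i^{-e}$. The moment identities follow. For the stated nodes,
$$|\lambda_i|=\frac{2(m!)^2}{(m-i)!\,(m+i)!}\le2,$$
so $\eta^{-1}\le2m^2\sum_ii^{-2}\le4m^2$. ∎

## B Proofs of the main results

### B.1 Proof of Theorem 4 and Corollary 5

By symmetry, it suffices to treat one arm and one rotation of the folds.

**Bias.** For $t,h\in\{1,1/2,\dots,2^{-J}\}$, let $p(t,h)=\mathbf P(t\le\pi<2t,\ H=h)$. Apply Markov's inequality to $\mathcal T(\gamma)$, and apply (9) at side $h/2$. This gives
$$p(t,h)\lesssim t^\gamma\wedge(Nth^d)^{-s}\le t^{\gamma(1-r/s)}(Nth^d)^{-r}=N^{-r}t^{\gamma-\kappa r}h^{-dr}. \tag{11}$$
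For $h=2^{-J}$, (9) is not needed because $Nth^d\le1$. The interpolation is valid since $r\le r_{\rm t}<s$.

By Lemma 12, apart from the term $1/n$, this layer contributes $O(N^{-r}F(t,h))$ to $\mathbf E[ab]$, where
$$F(t,h)=t^{\gamma-\kappa r}h^{\beta-dr}(1\wedge h^\alpha/t).$$
In the coordinates $(\log t,\log h)$, the function $\log F$ is linear on each of the two cones bounded by the rays $t=1$, $t=h^\alpha$ and $h=1$. On these rays $F$ equals, respectively,
$$h^{\alpha+\beta-dr},\qquad h^{\gamma\alpha+\beta-(\kappa\alpha+d)r},\qquad t^{\gamma-\kappa r}.$$
All three are at most one by (2), so $F\le1$. Since $Q(\pi<2^{-J})\lesssim n^{-\gamma}$ and $r\le\gamma\wedge1$, summing over the layers gives
$$\mathbf E[ab]\lesssim J^2N^{-r}\le J^{11}n^{-r}. \tag{12}$$

**Stochastic terms.** Take $\Omega=\{\pi\ge n^{-1/(1+\gamma)}\}$ and $V=\int_\Omega\pi^{-1}dQ$. The bound on $\mathcal T(\gamma)$ gives
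$$Q(\Omega^c)\lesssim n^{-\gamma/(1+\gamma)}\le n^{-r},\qquad \sqrt{V/n}\lesssim n^{-1/2}\vee n^{-\gamma/(1+\gamma)}.$$
By Lemma 12, $\mathbb E[\pi|\hat w|\mid\mathcal G]\lesssim1$. Hence $\mathbb E[\mathbf 1_{\Omega^c}(|\hat\phi|+|\phi|)]\lesssim n^{-r}$. Also $\mathbb E[\mathbf 1_\Omega\phi^2]\lesssim V$, so
$$\mathbb E|\mathbb P_n\phi-\psi|\lesssim n^{-1/2}+n^{-r}.$$

If $\gamma\le1$, we use $\Delta\lesssim V$. The last term of (10) is then $O(J^{5/2}n^{-r})$, which completes this case.

Let $\gamma>1$. Choose a dyadic $h\asymp n^{-1/(\alpha+2d)}$ and $t=h^{\alpha/2}$. Lemma 12 and (9) give
$$\mathbf E[a+b]\lesssim t^\gamma+(Nth^d)^{-s}+h^{\alpha/2}+h^\beta+1/n\lesssim n^{-c}.$$
As $a$ and $b$ are bounded, Hölder's inequality yields
$$\Delta\lesssim\mathbf E[a+b]^{1-1/\gamma}+J/k\lesssim J^{-7}.$$
Combining this with (10) and (12),
$$\mathbb E|\hat\psi-\mathbb P_n\phi|\lesssim J^{11}n^{-r}+J^{-1}n^{-1/2}. \tag{13}$$
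Clipping cannot increase the error, so Theorem 4 follows.

If $r>1/2$, then $\gamma>1$, the variance of $\varphi$ is finite, and (13) is $o(n^{-1/2})$. Averaging over the rotations turns $\mathbb P_n$ into the average over all retained units. Clipping is inactive with probability tending to one. The central limit theorem now gives Corollary 5. ∎

### B.2 Proof of Theorem 6

We take $Y=0$ for controls and $Y\in\{0,1\}$ for treated units, so that $\tau=\int\mu\,dQ$. Le Cam's two-point bound [20, Theorem 2.2] says that the risk is at least a constant times the difference in $\tau$ between two laws whose samples have bounded Kullback–Leibler divergence. Uniform $Q$, $\pi=1/2$ and $\mu=1/2\pm n^{-1/2}/4$ therefore give the term $n^{-1/2}$.

For the other terms we construct two priors on the class, indexed by $\pm$. Suppose that the two mixture laws of the sample have total variation distance $o(1)$. Suppose also that, with probability tending to one, $\tau\ge1/2+\delta_n$ under one prior and $\tau\le1/2-\delta_n$ under the other. The test $\mathbf 1\{\hat\tau>1/2\}$ has total error at least $1-o(1)$, and so $\mathcal R_n\ge\delta_n/4$ for large $n$.

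Fix smooth functions $\chi,\omega$ with values in $[0,1]$ and compact support in $(0,1)^d$, such that $\chi\not\equiv0$ and $\omega=1$ on the support of $\chi$. Given $W$ disjoint cubes of side $h\le1$, let $\chi_j,\omega_j$ be the rescaled copies on cube $j$. A sum of such bumps with heights $O(h^\beta)$ has bounded $\beta$-Hölder norm, and likewise for $\alpha$.

**Construction I: small propensities.** Fix $Q$, a level $t\le h^\alpha\wedge\frac12$ and a baseline propensity $\pi_0$. Suppose that on the union of the $W$ cubes, $\pi_0=t$ and $Q$ is uniform with total mass $v$. Draw independent pairs $(U_j,\sigma_j)$ from Lemma 15 with $e=0$, and set
$$\pi=\pi_0+t\sum_j(U_j-1)\omega_j,\qquad \mu=\frac12\Big(1\pm h^\beta\sum_j\sigma_j\chi_j\Big).$$
Then
$$\tau-\frac12=\pm\frac{vh^\beta\int\chi}{2}\cdot\frac1W\sum_j\sigma_j.$$
If $W\eta^2\to\infty$, Chebyshev's inequality gives a separation $\delta_n\asymp\eta vh^\beta$.

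Condition on the covariates, whose law is the same under both priors. Different cubes are then independent. Since $\pi=tU_j$ on the support of $\chi_j$, the law of $(A,Y)$ at a point $x$ of cube $j$ is $\rho_x+tU_j\nu_{x,\pm\sigma_j}$. Here $\rho_x$ is a probability measure not depending on $(U_j,\sigma_j)$ or on the prior, and
$$\nu_{x,\sigma}=\omega_j(x)\Big[\frac{1+h^\beta\sigma\chi_j(x)}2\,\delta_{(1,1)}+\frac{1-h^\beta\sigma\chi_j(x)}2\,\delta_{(1,0)}-\delta_{(0,0)}\Big]$$
has variation norm at most $2$.

Expand the product over the $n_j$ units in the cube. The difference between the two mixtures is
$$\sum_{I\ne\emptyset}t^{\#I}\,\mathbb E[\sigma U^{\#I}]\Big(\bigotimes_{i\in I}\nu_{X_i,1}-\bigotimes_{i\in I}\nu_{X_i,-1}\Big)\otimes\bigotimes_{i\notin I}\rho_{X_i}.$$
The terms with $\#I<m$ vanish. The total variation distance on this cube is thus at most $\sum_{i\ge m}\binom{n_j}i(2t)^i$. Since $\mathbb E\binom{n_j}i\le(nv/W)^i/i!$, summing over the cubes gives
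$$\mathrm{TV}\le W\sum_{i\ge m}\frac{\Lambda^i}{i!}, \tag{14}$$
with $\Lambda=2ntv/W$.

We now choose the parameters. Take $m=\lceil\log n\rceil$, the nodes $i^2/m^2$, and
$$v=(t/m^2)^\gamma,\qquad z=\lceil v^{1-1/s}\rceil.$$
Let $Q$ put mass $v$ uniformly on $[0,z)\times[0,1)^{d-1}$ and mass $1-v$ uniformly on $[-2,-1)\times[0,1)^{d-1}$. Let $\pi_0$ interpolate, through a fixed smooth cutoff, between $1/2$ on $\{x_1\le-1\}$ and $t$ on $\{x_1\ge0\}$. For an integer $1/h$, divide the first box into $W=zh^{-d}$ cubes. Then
$$\mathcal T(\gamma)\le2^\gamma+1,\qquad \mathcal S(s)\le1+z^sv^{1-s}\le3,\qquad \Lambda\le2nt^\kappa h^d.$$
We use two choices of $(t,h)$:

- $1/h=\lceil(2n)^{1/(\kappa\alpha+d)}\rceil$ and $t=h^\alpha$;
- $1/h=m^5$ and $t=(2n)^{-1/\kappa}$.

In both, $t\le h^\alpha\wedge\frac12$ for large $n$, $\Lambda\le1$, $W\eta^2\to\infty$, and $W$ is at most polynomial in $n$. So (14) is at most $2W/m!\to0$. Up to powers of $\log n$, the separation $\eta vh^\beta$ equals $n^{-r_{\rm m}}$ for the first choice and $n^{-r_{\rm t}}$ for the second.

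**Construction II: rough designs.** The term $r_{\rm b}$ needs proof only when $\alpha+\beta<d/2$. Divide $[0,1)^d$ into $W=h^{-d}$ cubes. Draw $(U_j,\sigma_j)$ from Lemma 15 with $e=1$, together with independent uniform signs $\zeta_j$. Put $\bar U=W^{-1}\sum_jU_j$. On cube $j$, let $Q$ have density $U_j/\bar U$, and set
$$\pi=\frac{1+h^\alpha\zeta_j\chi_j}2,\qquad \mu=\frac12\Big(1\pm\frac{h^\beta\sigma_j\zeta_j\chi_j}{1+h^\alpha\zeta_j\chi_j}\Big).$$
Elsewhere take $\pi=\mu=1/2$. For small $h$, these laws belong to the class and $\pi\in[1/4,3/4]$. We have
$$\tau-\frac12=\pm\frac{h^\beta}{2\bar U}\cdot\frac1W\sum_jU_j\sigma_jG(\zeta_j),\qquad G(\zeta)=\int\frac{\zeta\chi}{1+h^\alpha\zeta\chi}.$$
Here $|G|\le2$, $\bar U\le1$, and
$$\mathbb EG(\zeta)=-h^\alpha\int\frac{\chi^2}{1-h^{2\alpha}\chi^2}.$$
If $W\eta^2h^{2\alpha}\to\infty$, Chebyshev's inequality gives a separation $\delta_n\asymp\eta h^{\alpha+\beta}$.

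Let $u_{\min}$ be the smallest node. Replace the sample by a Poisson process whose covariate intensity on cube $j$ is $2nU_j/u_{\min}$. It has at least $n$ points with probability at least $1-e^{-cn}$, and $n$ of them chosen at random then form a sample from the model. It therefore suffices to compare the Poisson mixtures, under which the cubes are independent.

The count in cube $j$ is Poisson with mean $\Lambda U_j/2$, where now $\Lambda=4n/(Wu_{\min})$. Given that the count is $i$, let $\rho_{i,\pm\sigma_j}$ be the law of the observations in the cube, averaged over $\zeta_j$. It does not involve $U_j$. Both $\pi$ and $\pi\mu$ are affine in $\zeta_j$, with constant terms $1/2$ and $1/4$, so $\rho_{i,1}=\rho_{i,-1}$ for $i\le1$. The difference between the mixtures on one cube is therefore
$$\sum_{i\ge2}\mathbb E\Big[\sigma\,e^{-\Lambda U/2}\frac{(\Lambda U/2)^i}{i!}\Big](\rho_{i,1}-\rho_{i,-1}).$$
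Expand the exponential. The powers $U^2,\dots,U^{m-1}$ contribute zero, and the absolute coefficients of $U^p$ sum to at most $\Lambda^p/p!$. Thus (14) holds again.

Take the same $m$ and nodes as before, and $1/h=\lceil(4nm^2)^{1/d}\rceil$. Then $\Lambda\le1$ and (14) tends to zero. Moreover $W\eta^2h^{2\alpha}\to\infty$ because $\alpha<d/2$. The separation is $n^{-r_{\rm b}}$ up to a power of $\log n$. ∎

### B.3 Proof of Theorem 7

**Upper bound for $\alpha\gamma\ge d$.** By (1), for every $x\in[0,1]^d$,
$$\int_{[0,1]^d}(\pi(x)+\|x-y\|^\alpha)^{-\gamma}\,dy\lesssim M.$$
The left side tends to infinity as $\pi(x)\to0$, uniformly in $x$. Hence $\pi$, and similarly $1-\pi$, is bounded below uniformly over the class. Theorem 4 and Corollary 5 then apply with $s=1$ and an arbitrarily large overlap index, for which $r_{\rm m}$ and $r_{\rm t}$ exceed $1/2$.

In the remaining upper bounds, $\alpha\gamma<d$. By (1), a cell in $[0,1]^d$ of side $h$ that meets $\{\pi<2t\}$ lies in $\{\pi\le C(t\vee h^\alpha)\}$. Each such cell has mass at least $h^d/\theta$, so there are $O((t\vee h^\alpha)^\gamma h^{-d})$ of them. By (8),
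$$\mathbf P(t\le\pi<2t,\ H>h)\lesssim\frac{(t\vee h^\alpha)^\gamma}{Nth^d}. \tag{15}$$

**Upper bound for $\gamma\ge1$.** Let
$$r'=\frac{\alpha+\beta}d\wedge\frac{\gamma\alpha+\beta}{\alpha+d}\wedge\frac\gamma{1+\gamma}.$$
Repeat Appendix B.1, interpolating between $t^\gamma$ and (15) with weights $1-r'$ and $r'$. The function $F$ becomes
$$t^{\gamma-(1+\gamma)r'}(t\vee h^\alpha)^{\gamma r'}h^{\beta-dr'}(1\wedge h^\alpha/t).$$
On the three rays it equals $h^{\alpha+\beta-dr'}$, $h^{\gamma\alpha+\beta-(\alpha+d)r'}$ and $t^{\gamma-(1+\gamma)r'}$, so it is at most one. The stochastic terms are handled as before, since $r'\le\gamma/(1+\gamma)$. Thus Theorem 4 and Corollary 5 hold with $r'$ in place of $r$. Finally, $r'\wedge\frac12=\bar r\wedge\frac12$, and $r'>\frac12$ exactly when $\bar r>\frac12$.

**Upper bound for $\gamma<1$.** Put
$$h_*=n^{-1/(2\beta+d+d/\gamma)},\qquad t_*=h_*^{d/\gamma},\qquad\text{so that}\qquad nt_*h_*^{2\beta+d}=1.$$
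We make two changes to the estimator. The outcome smoother now selects the smallest cell with $K_B(x)\ge k\vee nt_*|B|$. The weight $\hat w$ is set to zero on every $T_l$ with $t_l<t_*$. We also omit $R_\mu$ from the definition of $H$. The proofs of (8), (10), (15), and of the bound on $a$ over $\{\pi\ge t_*\}$ are unaffected, and now $b\lesssim(1\wedge R_\mu)^\beta$.

Let $t\ge t_*$ and let $h$ be a cell side with $nth^d\ge k$. Consider a cell of side $h$ on half of which $\pi\ge t/c_1$. By Lemma 11, it meets the new depth requirement at any given point with probability at least $1-Ce^{-k}$. The other cells in $[0,1]^d$ have total volume $O(t^\gamma)$. Hence
$$\mathbf P(R_\mu>h)\lesssim t^\gamma. \tag{16}$$
If $t=t_*$ and $h$ is a large enough multiple of $h_*$, there are no such other cells. So $b\lesssim h_*^\beta$ outside an event of probability $Ce^{-k}$.

For $t\in[t_*,1]$, let $h_t$ be the smallest dyadic number with $Nth_t^d\ge1$. Then $h_t\le h_*$ for large $n$. If $h_t^\alpha\le t$, sum (15) over the layers at levels $t,2t,4t,\dots$. Since $\gamma<1$, this gives $\mathbf P(\pi\ge t,\ H>h_t)\lesssim t^\gamma$. If $h_t^\alpha>t$, we only use $a\lesssim1$. In either case, by (16), outside an event of probability $O(t^\gamma)$,
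$$ab\lesssim h_t^\beta(1\wedge h_t^\alpha/t)+1/n.$$
Integrating these quantile bounds over dyadic ranges of $t$ gives
$$\mathbf E[ab]\lesssim t_*^\gamma h_*^\beta+J\sup_{t_*\le t\le1}t^\gamma h_t^\beta(1\wedge h_t^\alpha/t)+1/n.$$
Up to constants, the function in the supremum is a piecewise power of $t$, whose only possible breakpoint is $N^{-\alpha/(\alpha+d)}$. Its values at $1$, at the breakpoint and at $t_*$ are at most of order $N^{-(\alpha+\beta)/d}$, $N^{-(\gamma\alpha+\beta)/(\alpha+d)}$ and $h_*^{\beta+d}$. Therefore $\mathbf E[ab]\lesssim JN^{-\bar r}$.

Take $\Omega=\{\pi\ge t_*/4\}$. Then
$$\frac1n\int_\Omega\frac{dQ}\pi\lesssim\frac{t_*^{\gamma-1}}n=h_*^{2(\beta+d)}.$$
So both the stochastic term in (10) and the standard deviation of $\mathbb P_n[\mathbf 1_\Omega\phi]$ are $O(J^{5/2}h_*^{\beta+d})$.

Off $\Omega$ we have $\hat w=0$, hence $\hat\phi=\hat\mu$ and $a=1$. There, the sampling error of the evaluation fold is $O(n^{-1/2})$, and the bias is bounded by $\mathbf E[ab]$. Splitting by selected cell as for $I_2$, the remaining term satisfies
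$$\mathbb E\Big(\int_{\Omega^c}(\hat\mu-\bar\mu)\,dQ\Big)^2\lesssim J\sum_B\frac{Q(B\cap\Omega^c)^2}{nt_*|B|}\lesssim\frac{J^2t_*^{\gamma-1}}n.$$
The total risk is therefore $O(J^Cn^{-\bar r})$.

**Lower bounds.** The two-point construction for $n^{-1/2}$ is already regular. For the other terms, fix $\varepsilon>0$, an integer $m>1+1/\varepsilon$, and $m$ distinct nodes in $[1/2,1]$. Then $\eta$ does not depend on $n$.

When $\alpha+\beta<d/2$, use Construction II with $1/h=\lceil n^{(1+\varepsilon)/d}\rceil$. The density lies in $[1/2,2]$ and overlap is strict, so the laws are regular. Since $\Lambda\le8n^{-\varepsilon}$, (14) tends to zero. The risk is at least of order $n^{-(1+\varepsilon)(\alpha+\beta)/d}$.

Now let $\alpha\gamma<d$ and let $Q$ be uniform. For small $t$ and $\ell\le t^{\gamma/d}$, define on $[0,1]^d$
$$\pi_0(x)=t+\frac1{4d}\sum_{i=1}^d(x_i-\ell)_+^\alpha.$$
Flattening $u\mapsto u_+^\alpha$ smoothly beyond $u=1$ extends $\pi_0$ to a $[0,1]$-valued function on $\mathbb R^d$ with bounded Hölder norm. Every $\pi$ between $\pi_0/2$ and $\pi_0$ satisfies (1), as does $1-\pi$. For such $\pi$,
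$$\mathcal T(\gamma)\lesssim\ell^dt^{-\gamma}+\int_{[0,1]^d}\|x\|^{-\alpha\gamma}dx\lesssim1.$$

Use Construction I on $[0,\ell)^d$, with
$$h=n^{-(1+\varepsilon)/(\alpha+d)},\qquad t=h^\alpha,\qquad \ell=h\lfloor t^{\gamma/d}/h\rfloor.$$
Then $v=\ell^d\asymp t^\gamma$ and $\Lambda=2n^{-\varepsilon}$. The number of cubes $W\asymp h^{\alpha\gamma-d}$ tends to infinity and is at most $n^{1+\varepsilon}$. So (14) tends to zero, and the risk is at least of order $n^{-(1+\varepsilon)(\gamma\alpha+\beta)/(\alpha+d)}$.

Finally, take $\pi=\pi_0$ with $(t,\ell)=(t_*,h_*)$, and $\mu=\frac12\big(1\pm h_*^\beta\chi(\cdot/h_*)\big)$. The Kullback–Leibler divergence between the two samples is $O(nt_*h_*^{2\beta+d})=O(1)$. The two values of $\tau$ differ by an amount of order $h_*^{\beta+d}$, which gives the last term of (3). Since $\varepsilon$ was arbitrary, the proof is complete. ∎

## C Proofs for Section 4.1 and the examples

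Write $B_z=z+[0,1)^d$. For $s<1$, Hölder's inequality gives
$$\mathcal S(s)\le\Big(\sum_zQ(B_z)(1+\|z\|)^\rho\Big)^{1-s}\Big(\sum_z(1+\|z\|)^{-\rho(1-s)/s}\Big)^{s}.$$
This is finite when $\mathbb E\|X\|^\rho<\infty$ and $s<\rho/(\rho+d)$.

Example 8 follows by substitution in (2) and (3). In Example 9 all moments exist, so $\mathcal S(s)<\infty$ for every $s<1$. The bound $\Phi(-u)\gtrsim e^{-u^2/2}/(1+u)$ for $u\ge0$ gives $\mathcal T(\gamma)<\infty$ for every $\gamma<b^{-2}$. Under the stated condition, $r>1/2$ for $(\gamma,s)$ close enough to $(b^{-2},1)$, and Corollary 5 applies. ∎
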